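\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\adj}{adj}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\hh}{\hat h}

\begin{document}

\title[Irrationality exponents of Mahler numbers]{The optimal bound for the irrationality exponent of Mahler numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(x)\in\Q[[x]]$ satisfy a $k$-Mahler equation of order $d$, possibly inhomogeneous. Bell, Bugeaud and Coons showed that $F(1/b)$ is never a Liouville number. We prove that its irrationality exponent is at most $1+k+\cdots+k^d$, whatever the coefficients of the equation, and that this value is attained for all $k$ and $d$. At this exponent a Liouville inequality holds up to a power of the logarithm, which cannot be omitted. We also find the optimal bound at every rational point of the unit disc, and over number fields. For homogeneous equations the bound drops to $k^d+1$.
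\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Real numbers whose digits are produced by a finite automaton belong to a larger class defined by functional equations. Let $k\ge2$ and $d\ge1$ be integers. A power series $F(x)$ is a \emph{$k$-Mahler function} if
\begin{equation}\label{MFE}
a_{-1}(x)+\sum_{i=0}^d a_i(x)F(x^{k^i})=0
\end{equation}
for some polynomials $a_{-1}(x),\ldots,a_d(x)$ with $a_d\neq0$. We call $d$ the \emph{order} of the equation, and we call the equation \emph{homogeneous} if $a_{-1}=0$. When $F(x)\in\Q[[x]]$ and $b\ge2$ is an integer, the value $F(1/b)$, if defined, is a \emph{Mahler number}. Generating series of automatic sequences, and of the regular sequences of Allouche and Shallit \cite{AS}, are Mahler functions \cite{Be}.

The \emph{irrationality exponent} $\mu(\xi)$ of an irrational real number $\xi$ is the supremum of those $\mu$ for which $|\xi-p/q|<q^{-\mu}$ holds for infinitely many fractions $p/q$. It is always at least $2$, and $\xi$ is a Liouville number when it is infinite. Adamczewski and Cassaigne \cite{AC} proved that automatic numbers are not Liouville numbers, and Bell, Bugeaud and Coons \cite{BBC} extended this to Mahler numbers. For $F(x)\in\Z[[x]]$ satisfying a homogeneous equation whose coefficients have degree at most $H$, they obtained
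\begin{equation}\label{old}
\mu(F(a/b))\le 4^{H(k^d+1)d^2}k^{5d^2},
\end{equation}
provided that $\rho:=\log|a|/\log b$ is less than $1/(d+2)$ and that $a_0((a/b)^{k^n})\ne0$ for all $n\geq 0$. The last requirement is known as Mahler's condition. Without it, their bound is larger, depends on the size of the coefficients, and holds for a shorter range of $\rho$ \cite[Theorems 4.1 and 5.3]{BBC}.

Adamczewski and Faverjon \cite{AF26} have recently shown that no value of a Mahler function at an algebraic point is a Liouville number, or even a $U$-number. Their exponent is an unspecified constant depending on the function and the point. For equations of order one, the exponent can be estimated or computed from the Hankel determinants or the continued fraction of $F(x)$, when these are known; see \cite{BHWY,Ba,Ra}.

In this paper we determine how large the exponent can be. The answer depends only on $k$, $d$ and $\rho$. Throughout, we write
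$$\omega:=1+k+\cdots+k^d.$$

\begin{thm}\label{main}
Let $F(x)\in\Q[[x]]$ satisfy \eqref{MFE}. Let $a/b$ be a reduced fraction with $0<|a|<b$ inside the disc of convergence of $F(x)$, and suppose that $F(a/b)$ is irrational. Then
$$\mu(F(a/b))\le\max\{2,(1-\rho)\omega\}.$$
For all $k$ and $d$ there is such a series in $\Z[[x]]$, convergent in the unit disc, for which equality holds at every $a/b$.
\end{thm}

Thus the largest exponent of a Mahler number of order $d$ is exactly $\omega$. For $k=2$ and $d=1$ it is $3$, attained by $\sum_{n\ge0}4^n/(b^{4^n}+1)$. Our second result describes what happens at the critical exponent. It applies to all irrational Mahler numbers.

\begin{thm}\label{log}
In the situation of Theorem \ref{main}, suppose that $(1-\rho)\omega>2$. Then there is a constant $C$ such that
$$\left|F(a/b)-\frac pq\right|\ge\frac1{q^{(1-\rho)\omega}(\log q)^C}$$
for all integers $p$ and all sufficiently large integers $q$. For all $k$ and $d$ there are Mahler numbers for which $(\log q)^C$ cannot be replaced by a constant.
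\end{thm}

For homogeneous equations, which are those of \eqref{old}, more is true.

\begin{thm}\label{hom}
If \eqref{MFE} is homogeneous, then the inequalities of Theorems \ref{main} and \ref{log} hold with $\omega$ replaced everywhere by $k^d+1$.
\end{thm}

We prove both bounds for the exponent over an arbitrary number field, at any place (Theorems \ref{general} and \ref{homgeneral}). The constant $k^d+1$ is attained as soon as the field contains the $(k^d+1)$-th roots of unity. Over $\Q$, our homogeneous examples show only that the supremum of $\mu(F(1/b))$ lies between $k^d$ and $k^d+1$, and we do not know its exact value.

The $k$-kernel of a sequence $\{f(n)\}_{n\ge0}$ consists of the subsequences $\{f(k^jn+l)\}_{n\ge0}$ with $0\le l<k^j$. The sequence is \emph{$k$-regular} when these span a space of finite dimension.

\begin{cor}\label{regular}
Suppose that the $k$-kernel of a rational sequence $\{f(n)\}_{n\ge0}$ spans a space of dimension at most $L$. If $b\geq 2$ is an integer and $\xi=\sum_{n\ge0}f(n)b^{-n}$ is irrational, then $\mu(\xi)\le k^L+1$. For all $k$, $L$ and $b$ there is such a number with $\mu(\xi)\ge k^L$.
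\end{cor}

The earlier bound was $39^{(2^6k)^L}$ \cite[Theorem 7.2]{BBC}. For an automatic sequence whose kernel has $m$ elements we get $k^m+1$, whereas the bound of \cite{AC} is this number multiplied by $k$ and by the size of an alphabet.

The proofs in \cite{AC,BBC} construct one sequence of good approximations and compare all other fractions with it. We show instead that every approximation of exponent greater than $2$ comes from Hermite--Pad\'e approximations to the functions. Two borrowed ideas are used for this. Applying the Subspace Theorem to truncated power series at $S$-units is due to Corvaja and Zannier \cite{CZ}. Slowly varying coefficients are handled by Steinmetz's device of multiplying by monomials, as in the work of Ru and Vojta \cite{RV} on moving targets. Because of the Subspace Theorem, our proof of Theorem \ref{log} is not effective.

Section \ref{zero} contains a zero estimate, and Section \ref{seq} contains the two Diophantine lemmas on which the rest depends. In Section \ref{cond} we dispose of Mahler's condition. The bound for the exponent is proved in Section \ref{upper} and refined in Section \ref{crit}. Section \ref{homsec} treats homogeneous equations and regular series, and Section \ref{ex} gives the examples.

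\section{A zero estimate}\label{zero}

In this section, we fix notation and bound the order of vanishing of linear forms in Mahler functions.

\begin{notn}\label{notn} The following conventions hold throughout.
\begin{enumerate}
\item $K$ is a number field, with its absolute values normalised as in \cite{BG}, so that the product formula holds. We use the maximum norm on vectors and put $h(\by)=\sum_{v'}\log|\by|_{v'}$ for $\by\neq0$. For $\beta\in K$ we put $h(\beta)=h(1,\beta)$.
\item $v$ is a fixed place of $K$. For $\xi\in K_v\setminus K$, we let $\mu_K(\xi)$ be the supremum of those $\mu$ for which $|\xi-\beta|_v\le e^{-\mu h(\beta)}$ has infinitely many solutions $\beta\in K$. By Dirichlet's theorem, $\mu_K(\xi)\ge2$.
\item $\alpha\in K$ satisfies $0<|\alpha|_v<1$. We put $\alpha_n=\alpha^{k^n}$ and $\theta=-\log|\alpha|_v/h(\alpha)\in(0,1]$. Replacing $\alpha$ by $\alpha_n$ does not change $\theta$. If $K=\Q$, $v=\infty$ and $\alpha=a/b$, then $\mu_K=\mu$ and $\theta=1-\rho$.
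\item $\nu$ is the order of vanishing at $x=0$, and $\OO=\{f\in K(x):\nu(f)\ge0\}$. The degree of a polynomial vector is the largest degree of its entries. The subscript ${<}m$ denotes truncation of power series modulo $x^m$.
\item $\bF=[F_1,\ldots,F_r]^T$, with $r\ge2$ and $F_1=1$, is a vector of series in $K[[x]]$ which converge near $0$ in $K_v$, are linearly independent over $K(x)$, and satisfy $\bF(x)=A(x)\bF(x^k)$ with $A\in{\rm GL}_r(K(x))$.
\item $c(x)$ is a nonzero polynomial such that $B:=cA^{-1}$ has polynomial entries. For a row vector $\bw\in K(x)^r$ we put $\Phi\bw=\bw(x^k)B(x)$, so that
\begin{equation}\label{Phi}
(\Phi\bw)\bF=c(x)\cdot(\bw\bF)(x^k).
\end{equation}
\item The point $\alpha$ is \emph{admissible} if it is inside the disc of convergence of $\bF$ and $c(\alpha_n)\det B(\alpha_n)\ne0$ for all $n\ge0$.
\end{enumerate}
\end{notn}

The substitution $x\mapsto x^k$ preserves linear independence of series over $K(x)$, as one sees by sorting the exponents in a relation modulo $k$. In particular, $\be_1A=\be_1$, where $\be_1=[1,0,\ldots,0]$. Also, if $F\notin K(x)$ satisfies \eqref{MFE} and converges near $0$, then the longest linearly independent vector of the form
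\begin{equation}\label{system}
\bF=[1,F(x),F(x^k),\ldots,F(x^{k^{r-2}})]^T
\end{equation}
is as in (5), with $r\le d+1$.

For admissible $\alpha$ and $\bu\in K^r$, put $\bu_n=\bu A(\alpha_0)\cdots A(\alpha_{n-1})$. Then
\begin{equation}\label{un}
\bu_n\bF(\alpha_n)=\bu\bF(\alpha)\qquad\text{and}\qquad h(1,\bu_n)=O(k^n).
\end{equation}

The next lemma sharpens \cite[Lemma 3.2]{BBC}. The constant $\omega$ already occurs in Coons's zero estimate \cite{Co} for the approximation of the series $F(x)$ by rational functions.

\begin{lem}\label{zerolem}
There is a constant $C$ with the following property. Let $\bw_1,\ldots,\bw_s\in K[x]^r$, with $s\geq 1$, be linearly independent over $K(x)$, of degree at most $D$, and such that $\nu(\bw_i\bF)\ge m$ for all $i$. If the vectors $\Phi^j\bw_i$ $(j\ge0,\ 1\le i\le s)$ span a $K(x)$-space $U$ of dimension $r'$, then
$$m\le(s+k+k^2+\cdots+k^{r'-s})D+C.$$
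\end{lem}

\begin{proof}
Let $\bv_1,\ldots,\bv_{r'}$ be a basis of the module $U\cap K[x]^r$. This module is a direct summand of $K[x]^r$, so the matrix with rows $\bv_j$ has a polynomial right inverse. Number the basis so that $\tau=\nu(\bv_1\bF)$ is the least of the finite numbers $\nu(\bv_j\bF)$.

The vectors $\Phi\bv_j$ are independent and lie in $U$, so $\bv_1=\sum_jf_j\Phi\bv_j$ with $f_j\in K(x)$. Then $\bv_1\adj B=\sum_j(f_j\det B)\bv_j(x^k)$, and the right inverse shows that each $f_j\det B$ is a polynomial. By \eqref{Phi} we get $\nu(\det B)+\tau\ge k\tau$. Hence $\tau\le\nu(\det B)$.

The span of the $\Phi^l\bw_i$ with $l\le j$ grows strictly with $j$ until it equals $U$. We can therefore complete $\bw_1,\ldots,\bw_s$ to a basis $\bw_1,\ldots,\bw_{r'}$ of $U$ in which $\bw_{s+j}$ has the form $\Phi^l\bw_i$ with $l\le j$ and $i\le s$. Thus $\deg\bw_{s+j}\le k^jD+O(1)$ and $\nu(\bw_{s+j}\bF)\ge m$. Let $\Delta$ be a nonzero $r'\times r'$ minor of this basis. By Cramer's rule, $\Delta\bv_1$ is a $K[x]$-linear combination of the basis, and so
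$$m\le\nu(\Delta)+\tau\le\sum_{j=1}^{r'}\deg\bw_j+\nu(\det B).$$
This gives the stated bound.
\end{proof}

\section{Sequences of algebraic points}\label{seq}

In this section, we study sequences in $K$ whose heights are comparable with those of a sequence of powers of $\alpha$. To avoid extracting subsequences repeatedly, we fix a nonprincipal ultrafilter on the positive integers. Limits and the words ``almost all $i$'' refer to this ultrafilter.

Given integers $N_i\to\infty$, put $z_i=\alpha_{N_i}$ and $\ell_i=-\log|z_i|_v$. Let $\KK$ be the set of sequences $y=(y_i)$ in $K$ with $\lim h(y_i)/\ell_i<\infty$, where two sequences are identified if they agree for almost all $i$. This is a field. We regard $K(x)$ as a subfield by means of $f\mapsto(f(z_i))$. For $y\in\KK$, and for a nonzero tuple $\by$ over $\KK$, put
$$\nu(y)=\lim\frac{-\log|y_i|_v}{\ell_i},\qquad \hh(\by)=\lim\frac{h(\by_i)}{\ell_i}.$$
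Since $\ell_i\to\infty$, the function $\nu$ is a valuation on $\KK$, and it extends the valuation $\nu$ of $K(x)$. We have $\hh(1,x)=1/\theta$, and $|\nu(y)|\le\hh(1,y)$ for $y\ne0$.

Suppose that the entries of $\by\in\KK^r$ have nonnegative valuation. Since $|\bF(z_i)-\bF_{<m}(z_i)|_v=O(|z_i|_v^m)$, we have
\begin{equation}\label{trunc}
|\by_i\bF(z_i)|_v\le e^{-(m+o(1))\ell_i}\quad\Longrightarrow\quad\nu(\by\bF_{<m})\ge m.
\end{equation}

We use the Subspace Theorem in the following form \cite[Theorem 7.2.2]{BG}.

\begin{thm}[Schmidt, Schlickewei]\label{ST}
Let $S$ be a finite set of places of $K$ and let $\varepsilon>0$. For each $v'\in S$ let $L_{v',1},\ldots,L_{v',n}$ be independent linear forms in $n$ variables over $K$. Then the nonzero $\bX\in K^n$ with
$$\Pi(\bX):=\sum_{v'\in S}\sum_{j=1}^n\log\frac{|L_{v',j}(\bX)|_{v'}}{|\bX|_{v'}}<-(n+\varepsilon)h(\bX)$$
lie in finitely many proper subspaces of $K^n$.
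\end{thm}

For a $K(x)$-subspace $E$ of $\KK$, let $E^+$ be the $\OO$-module $\{y\in E:\nu(y)\ge0\}$.

\begin{lem}\label{index}
Let $\by$ be a finite tuple over $\KK$ whose entries have least valuation $0$. Let $E$ be its span over $K(x)$, of dimension $s$, and let $\Lambda$ be its span over $\OO$. Then
$$\dim_K E^+/\Lambda\le s\,\hh(\by).$$
\end{lem}

\begin{proof}
Since $\OO$ is a discrete valuation ring, some subtuple of $\by$ is a basis of $\Lambda$. Passing to it does not increase the height, so assume that $\by=(y_1,\ldots,y_s)$ is a basis. It suffices to bound $\dim_K\Lambda'/\Lambda$ for finitely generated modules $\Lambda'$ with $\Lambda\subseteq\Lambda'\subseteq E^+$.

Choose a basis $y_1',\ldots,y_s'$ of $\Lambda$ and integers $e_j\ge0$ such that the $x^{-e_j}y_j'$ form a basis of $\Lambda'$. Then $\nu(y_j')\ge e_j$ and $\dim_K\Lambda'/\Lambda=\sum e_j$. After multiplying by a unit, we may write $y_j'=\sum_{j'}P_{jj'}(x)y_{j'}$, where $P$ is a polynomial matrix and $P(0)$ is invertible.

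Let $D$ be a large integer, let $n=sD$, and let $\bX=(x^ly_j)_{0\le l<D,\,1\le j\le s}$. Then $\hh(\bX)=\hh(\by)+(D-1)/\theta$. Let $S$ consist of the archimedean places and those at which $\alpha$ has absolute value different from $1$. At places of $S$ other than $v$, take the coordinate forms. At $v$, take the forms $L_{l,j}$ obtained by expanding $x^ly_j'$ in terms of the $x^{l'}y_{j'}$ and deleting the terms with $l'\ge D$. Their matrix is block triangular with diagonal blocks $P(0)$, so they are independent. Moreover, $\nu(L_{l,j}(\bX))\ge\min\{l+e_j,D\}$, whence
$$\sum_{l,j}\big(\nu(L_{l,j}(\bX))-l\big)\ge D\sum_je_j-\sum_je_j^2.$$

We have $\log|\bX_i|_v=o(\ell_i)$. At $v'\ne v$, the absolute value of the coordinate of $\bX_i$ with index $(l,j)$, divided by $|\bX_i|_{v'}$, is at most $|z_i|_{v'}^l\max\{1,|z_i|_{v'}\}^{1-D}$. Since $z_i$ is an $S$-unit, the product formula gives
$$\lim\frac{\Pi(\bX_i)}{\ell_i}\le-D\sum_je_j+\sum_je_j^2-\frac{n(D-1)}\theta.$$
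The entries of $\bX$ are independent over $K$, so almost all $\bX_i$ lie outside any given proper subspace. By Theorem \ref{ST}, the limit is at least $-n\hh(\bX)$. Therefore $D\sum e_j\le sD\hh(\by)+\sum e_j^2$, and we let $D\to\infty$.
\end{proof}

The second lemma is elementary. It uses minimal bases in the sense of Forney \cite{Fo}. Linear functionals are applied to tuples entry by entry.

\begin{lem}\label{dual}
Let $\by\in\KK^n$ be nonzero, and let $E$ be the span of its entries over $K(x)$. The dual space $E^*$ has a basis $\lambda_1,\ldots,\lambda_s$ such that each $\lambda_j(\by)$ is a polynomial vector of degree at most $\theta\hh(\by)$.
\end{lem}

\begin{proof}
The map $\lambda\mapsto\lambda(\by)$ embeds $E^*$ in $K(x)^n$. The polynomial vectors in its image form a direct summand of $K[x]^n$. Choose a basis $\bw_j=\lambda_j(\by)$ of this module for which the sum of the degrees $\delta_j$ is least. The vectors of leading coefficients are then independent, since a relation among them would let us lower one degree.

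The matrix with rows $\bw_j$ has a right inverse over $K[x]$. The matrix with rows $x^{-\delta_j}\bw_j$ has full rank at every value of $1/x$, so it has a right inverse over $K[1/x]$. Using the first when $|z|_{v'}\le1$ and the second otherwise, we get
$$|\gamma_j|_{v'}\max\{1,|z|_{v'}\}^{\delta_j}\le C_{v'}\,|\gamma_1\bw_1(z)+\cdots+\gamma_s\bw_s(z)|_{v'}$$
for all $z,\gamma_1,\ldots,\gamma_s\in K$, with $C_{v'}=1$ at all but finitely many places. If $\gamma_j\ne0$, the product formula yields
$$\delta_jh(z)\le h\big(\gamma_1\bw_1(z)+\cdots+\gamma_s\bw_s(z)\big)+O(1).$$
Now $\by=\sum\gamma_j\bw_j$, where $\gamma_1,\ldots,\gamma_s$ is the basis of $E$ dual to the $\lambda_j$. Applying the inequality for almost all $i$ gives $\delta_j/\theta\le\hh(\by)$.
\end{proof}

\section{Dispensing with Mahler's condition}\label{cond}

In this section, we move from an arbitrary point to an admissible one without enlarging the system. For complex values, the next lemma is due to Adamczewski and Faverjon \cite{AF17}, building on Philippon \cite{Ph}. We include a short proof that is valid at every place.

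\begin{lem}\label{LI}
If $\alpha$ is admissible, then $F_1(\alpha),\ldots,F_r(\alpha)$ are linearly independent over $K$.
\end{lem}

\begin{proof}
Suppose that $\bu\bF(\alpha)=0$ with $\bu\ne0$, and take $N_i=i$. By \eqref{un}, the sequence $(\bu_i)$ defines a nonzero vector over $\KK$. Divide it by an entry of least valuation to obtain $\by$, and let $E$ and $\Lambda$ be as in Lemma \ref{index}. Write $\by=\sum\gamma_j\bw_j$, where the $\gamma_j$ form a basis of $\Lambda$ and the $\bw_j\in\OO^r$ are nonzero. Then $\tau=\nu(\bw_1\bF)$ is finite.

For $m>\tau$, the element $x^{-m}\by\bF_{<m}$ lies in $E^+$ by \eqref{trunc}, and its coordinate along $\gamma_1$ has valuation $\tau-m$. Thus $\dim_KE^+/\Lambda\ge m-\tau$ for all large $m$, contrary to Lemma \ref{index}.
\end{proof}

\begin{prop}\label{reduce}
Let $F\in K[[x]]$ satisfy \eqref{MFE}, let $\alpha$ be inside its disc of convergence in $K_v$, and suppose that $F(\alpha)\notin K$. Let $\bF$ be given by \eqref{system}. For all large $n$, the point $\alpha_n$ is admissible and $F(\alpha)=\bu\bF(\alpha_n)$, where $\bu\in K^r$ is the value at $\alpha$ of the second row of $A(x)A(x^k)\cdots A(x^{k^{n-1}})$.
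\end{prop}

\begin{proof}
We have $F\notin K(x)$, so $\bF$ is defined, and $\alpha_n$ is admissible for large $n$ because $\alpha_n\to0$. Write the row in question as $\bw(x)/g(x)$, where $g$ and the entries of $\bw$ are polynomials without a common factor. Then $g(\alpha)F(\alpha)=\bw(\alpha)\bF(\alpha_n)$. If $g(\alpha)=0$, then $\bw(\alpha)\neq0$, which contradicts Lemma \ref{LI}.
\end{proof}

\section{The upper bound for the irrationality exponent}\label{upper}

In this section, we convert good approximations to a value into good approximations to the functions, and then apply the zero estimate.

\begin{notn}\label{notn2} We add the following to Notation \ref{notn}.
\begin{enumerate}
\item The point $\alpha$ is admissible, $\bu\in K^r$, and $\xi=\bu\bF(\alpha)\notin K$.
\item $\mu>2$, and the $\beta_i\in K$ satisfy $h(\beta_i)\to\infty$ and $|\xi-\beta_i|_v\le e^{-\mu h(\beta_i)}$.
\item Given $T\ge1$, we define $N_i$ for large $i$ by $T\le h(\beta_i)/\ell_i<kT$ and form the field $\KK$. We put $\beta=(\beta_i)$ and $t=\hh(1,\beta)\in[T,kT]$.
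\item We put $\bu^*=(\bu_{N_i})$ and $\by=\bu^*-\beta\be_1\in\KK^r$. Thus $\by_i\bF(z_i)=\xi-\beta_i$, and $\by\neq0$.
\end{enumerate}
\end{notn}

\begin{prop}\label{transfer}
Let $\varepsilon>0$. If $T$ is large enough, then $\by$ lies in the $\KK$-span of those $\bw\in K[x]^r$ for which
$$\deg\bw\le(\theta+\varepsilon)t\qquad\text{and}\qquad\nu(\bw\bF)\ge\lfloor\mu t\rfloor.$$
\end{prop}

\begin{proof}
Put $m=\lfloor\mu t\rfloor$ and $D=\lfloor(\theta+\varepsilon)t\rfloor$. Fix $\eta>0$ with
\begin{equation}\label{eta}
2+\eta<\mu\qquad\text{and}\qquad\eta(\mu+\theta+\varepsilon)<\varepsilon.
\end{equation}
By \eqref{un} there is an integer $\sigma$, independent of $T$, with $\hh(1,\bu^*)\le\sigma$. The entries of the tuple $(1,x^\sigma,x^\sigma\bu^*)$ have nonnegative valuation, and its height is at most $C_0=\sigma+\sigma/\theta$. Let $\mathbf M_L$ be the tuple of monomials of degree $L$ in these entries. Let $E_L$ and $\Lambda_L$ be its spans over $K(x)$ and $\OO$, and put $n_L=\dim E_L$.

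The spaces $E_L$ increase with $L$, and $1\le n_L\le(L+1)^{r+1}$. Hence we can choose $L$, and then $J\ge L$, both bounded in terms of $\eta$ and $r$ alone, such that
\begin{equation}\label{growth}
n_{L+1}\le(1+\eta)n_L\qquad\text{and}\qquad n_{J+1}\le(1+\eta)n_{J-L}.
\end{equation}
Let $C_1$ be an upper bound for $(J+1)C_0$ that is independent of $T$.

Put $\beta'=x^\sigma\beta$. For $l\le J$, let $\bX_l$ be the tuple $(\mathbf M_{l+1},\beta'\mathbf M_l)$. Its spans over $K(x)$ and $\OO$ are
$$G_l=E_{l+1}+\beta'E_l\qquad\text{and}\qquad\Gamma_l=\Lambda_{l+1}+\beta'\Lambda_l.$$
We have $\hh(\bX_l)\le t+C_1$. Since $\beta_i\to\xi$, we have $\nu(\beta)=0$, so the entries of $\bX_l$ have least valuation $0$. The element $y=x^\sigma\by\bF_{<m}$ satisfies $y+\beta'\in\Lambda_1$, and $\nu(y)\ge m$ by \eqref{trunc}. We therefore have an $\OO$-linear map
$$\psi_l:\Lambda_l/x^m\Lambda_l\longrightarrow G_l^+/\Gamma_l,\qquad f\longmapsto x^{-m}yf.$$

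\emph{Step I. The space $G_J$ is only slightly larger than $E_J$.} Suppose that $E_{L+1}\cap\beta'E_L=0$. The component of $x^{-m}yf$ in $\beta'E_L$ is then $-\beta'x^{-m}f$, so $\psi_L$ is injective. Lemma \ref{index} gives $mn_L\le(2+\eta)n_L(t+C_1)$, which is false for large $T$ by \eqref{eta}. Hence there is a nonzero $Q\in E_L$ with $\beta'Q\in E_{L+1}$.

The space $E'=\{f\in E_J:\beta'f\in E_{J+1}\}$ contains $QE_{J-L}$, so $\dim E'\ge n_{J-L}$. Put $s=\dim G_J=n_{J+1}+n_J-\dim E'$. By \eqref{growth},
\begin{equation}\label{codim}
n_J-\dim E'\le s-n_J\le\eta s.
\end{equation}

\emph{Step II. The image of $\psi_J$ is small.} If $f\in\Lambda_J\cap E'$, then $x^{-m}yf\in E_{J+1}^+$. By Lemma \ref{index} applied to $\mathbf M_{J+1}$, the image of $\Lambda_J\cap E'$ has dimension at most $sC_1$ over $K$. This submodule is a direct summand of $\Lambda_J$, and a complement has rank at most $\eta s$. So if $\Gamma'=\Gamma_J+x^{-m}y\Lambda_J$, then
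\begin{equation}\label{image}
\dim_K\Gamma'/\Gamma_J\le s(\eta m+C_1).
\end{equation}

\emph{Step III. Construction of the vectors $\bw$.} By Lemma \ref{dual}, the $\lambda\in G_J^*$ for which $\lambda(\bX_J)$ is a polynomial vector of degree at most $D$ form a $K$-space of dimension at least $s(D+1-\theta t-C_1)$. They all map $\Gamma_J$ into $\OO$. Let $\mathcal L$ be the subspace of those which map $\Gamma'$ into $\OO$. The dual lattices of $\Gamma'$ and $\Gamma_J$ have a quotient of the same dimension as $\Gamma'/\Gamma_J$. Hence \eqref{image} and \eqref{eta} give, for large $T$,
\begin{equation}\label{many}
\dim_K\mathcal L\ge s(\varepsilon t-\eta\mu t-2C_1)>\eta s(D+1).
\end{equation}
For $\lambda\in\mathcal L$ and an entry $f$ of $\mathbf M_J$, put $\bw=\lambda(x^\sigma f\by)$. Each entry of $x^\sigma f\by$ is an entry of $\bX_J$ or a difference of two, so $\bw$ is a polynomial vector of degree at most $D$. Also $\bw\bF_{<m}=\lambda(yf)\in x^m\OO$, so $\nu(\bw\bF)\ge m$.

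Suppose that $\by$ is not in the $\KK$-span of these vectors. Then some column $\mathbf g\in K(x)^r$ annihilates all of them, while $\by\mathbf g\ne0$. Every $\lambda\in\mathcal L$ then vanishes on $(\by\mathbf g)E_J$, a subspace of $G_J$ of dimension $n_J$. By \eqref{codim}, the vectors $\lambda(\bX_J)$ with $\lambda\in\mathcal L$ lie in a $K(x)$-space of dimension at most $\eta s$. They are therefore determined by a fixed set of at most $\eta s$ of their entries. This gives $\dim_K\mathcal L\le\eta s(D+1)$, contrary to \eqref{many}.
\end{proof}

We can now prove the inequality of Theorem \ref{main} in its general form.

\begin{thm}\label{general}
Let $F\in K[[x]]$ satisfy \eqref{MFE}, let $\alpha$ be inside its disc of convergence in $K_v$, and suppose that $F(\alpha)\notin K$. With $r\le d+1$ as in \eqref{system}, we have
$$\mu_K(F(\alpha))\le\max\{2,\theta(1+k+\cdots+k^{r-1})\}\le\max\{2,\theta\omega\}.$$
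\end{thm}

\begin{proof}
Let $2<\mu<\mu_K(F(\alpha))$. By Proposition \ref{reduce} and Northcott's theorem, we may place ourselves in the setting of Notation \ref{notn2}, with the same $\theta$. Proposition \ref{transfer} supplies at least one nonzero $\bw$. Lemma \ref{zerolem} with $s=1$ gives
$$\lfloor\mu t\rfloor\le(1+k+\cdots+k^{r-1})(\theta+\varepsilon)t+C.$$
Let $T\to\infty$ and then $\varepsilon\to0$.
\end{proof}

Near the top of this range, one polynomial vector accounts for infinitely many of the approximations.

\begin{cor}\label{single}
In Notation \ref{notn2}, suppose that $\mu>\theta k^{r-1}$. After passing to a subsequence, there are integers $N_i$ with $k^{N_i}\asymp h(\beta_i)$ and a vector $\bw\in K[x]^r$ such that
\begin{equation}\label{prop}
\bu_{N_i-M}-\beta_i\be_1\in K^\times\cdot(\Phi^M\bw)(\alpha_{N_i-M})\qquad(0\le M\le N_i).
\end{equation}
\end{cor}

\begin{proof}
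We have $2+k+\cdots+k^{r-2}\le k^{r-1}$. For small $\varepsilon$ and large $T$, Lemma \ref{zerolem} with $s=2$ therefore shows that no two of the vectors in Proposition \ref{transfer} are independent. So $\by$ is a multiple of one of them, which is \eqref{prop} for $M=0$. The other cases follow from the identity
\[(\bu_n-\beta_i\be_1)B(\alpha_{n-1})=c(\alpha_{n-1})(\bu_{n-1}-\beta_i\be_1).\qedhere\]
\end{proof}

\section{A Liouville inequality at the critical exponent}\label{crit}

In this section, we prove the inequality of Theorem \ref{log}. We take $K=\Q$ and $v=\infty$, and we choose $c$ and $B$ with integer coefficients. By Proposition \ref{reduce}, we may assume that the value in question is $\xi=\bu\bF(\alpha)$, where $\alpha=a/b$ is admissible and $c\det B$ has no complex zero with $0<|x|\le|\alpha|$. We may also assume that $r=d+1$, since otherwise Theorem \ref{general} gives more.

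Fix a nonzero $\bw\in\Q[x]^r$. Let $\bw_n$ be a vector proportional to $\Phi^n\bw$ whose entries lie in $\Z[x]$ and have no common factor there. Put
$$R_n=\bw_n\bF,\qquad\delta_n=\deg\bw_n,\qquad\tau_n=\nu(R_n).$$

\begin{lem}\label{orbit}
There are real numbers $\delta$ and $\tau$ with $0\le\tau\le\omega\delta$ such that $\delta_n=\delta k^n+O(1)$ and $\tau_n=\tau k^n+O(1)$. For large $n$, we have
\begin{enumerate}
\item[(i)] $\log|R_n(\alpha)|=\tau_n\log|\alpha|+O(n)$;
\item[(ii)] $|\bw_n(x)|\le e^{O(n)}$ for all complex $x$ with $|x|\le|\alpha|$;
\item[(iii)] $|\bw_n(\alpha)|_p\ge e^{-O(n)}$ if $p=\infty$ or $p$ is a prime dividing $a$;
\item[(iv)] $h(\bw_n(\alpha))\ge\delta k^n\log b-O(n)$, provided that $\tau=\omega\delta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Phi\bw_n=g_n\bw_{n+1}$ with $g_n\in\Z[x]$. Then
\begin{equation}\label{back}
\det B(x)\cdot\bw_n(x^k)=g_n(x)\bw_{n+1}(x)\adj B(x).
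\end{equation}
The entries of $\bw_n(x^k)$ have no common factor, so $g_n$ divides $\det B$ in $\Z[x]$. Thus only finitely many polynomials occur as $g_n$. It follows that $\delta_{n+1}=k\delta_n+O(1)$. By \eqref{Phi}, we have $R_{n+1}(x)=(c/g_n)(x)R_n(x^k)$, so $\tau_{n+1}=k\tau_n+O(1)$. This gives $\delta$ and $\tau$, and Lemma \ref{zerolem} gives $\tau\le\omega\delta$.

We have $R_n(\alpha)=R_0(\alpha_n)\prod_{j<n}(c/g_j)(\alpha_{n-1-j})$. For large $n$, each factor $f(\alpha_l)$ here satisfies $|f(\alpha_l)|\asymp|\alpha_l|^{\nu(f)}$, with uniform constants. This proves (i).

The matrices $B/g_n$ are uniformly bounded on the circle $|x|=|\alpha|$. So (ii) follows by induction from the maximum principle.

For (iii), let $l\le n$. The vector $\bw_l(0)$ is nonzero and integral, and has size at most $e^{O(n)}$. Hence $|\bw_l(0)|_p\ge e^{-O(n)}$. Also
$$|\bw_l(\alpha_j)-\bw_l(0)|_p\le e^{O(n)}|\alpha_j|_p,$$
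by Schwarz's lemma if $p=\infty$ and by integrality otherwise. Since $|\alpha|_p<1$, we can choose $j\le n$ with $k^j=O(n)$ such that $|\bw_{n-j}(\alpha_j)|_p\ge e^{-O(n)}$. Applying \eqref{back} at the points $\alpha_{j-1},\ldots,\alpha_0$ gives $|\bw_{n-j}(\alpha_j)|_p\le e^{O(k^j)}|\bw_n(\alpha)|_p$, and (iii) follows.

Finally, let $\tau=\omega\delta>0$. For large $n$, Lemma \ref{zerolem} shows that the iterates of $\bw_n$ under $\Phi$ span a space of dimension $d+1$. Hence $\Delta_n=\det(\bw_n,\ldots,\bw_{n+d})\in\Z[x]$ is nonzero. Since
$$g_n\cdots g_{n+d}\,\Delta_{n+1}=\Delta_n(x^k)\det B$$
and a fixed nonzero polynomial vanishes at only finitely many $\alpha_j$, we have $\Delta_n(\alpha)\ne0$ for large $n$. As $F_1=1$, we may replace the first column of the determinant by $R_n,\ldots,R_{n+d}$. Using (i) and (ii), we obtain
$$\nu(\Delta_n)\ge\tau_n\qquad\text{and}\qquad|\Delta_n(\alpha)|\le|\alpha|^{\tau_n}e^{O(n)}.$$
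Now $\delta_n+\cdots+\delta_{n+d}=\tau_n+O(1)$. So the nonzero integer $I_n=b^{\delta_n+\cdots+\delta_{n+d}}\Delta_n(\alpha)$ is divisible by $a^{\tau_n}$, and $|I_n|\le|a|^{\tau_n}e^{O(n)}$.

Let $\gamma_n$ be the greatest common divisor of the entries of $b^{\delta_n}\bw_n(\alpha)$. It divides $I_n$, so its part prime to $a$ is at most $e^{O(n)}$. By (iii), so is its remaining part. Since
$$h(\bw_n(\alpha))=\delta_n\log b+\log|\bw_n(\alpha)|-\log\gamma_n,$$
the case $p=\infty$ of (iii) gives (iv).
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{log}]
We have $h(p/q)\le\log q+O(1)$ for $p/q$ near $\xi$. So if the inequality fails for every $C$, there are $\beta_i\in\Q$ with $h(\beta_i)\to\infty$ and
\begin{equation}\label{fail}
-\log|\xi-\beta_i|\ge\theta\omega h(\beta_i)+i\log h(\beta_i).
\end{equation}
Corollary \ref{single} applies with $\mu=\theta\omega$. We use Lemma \ref{orbit} for the resulting vector $\bw$, and write $N=N_i$.

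By \eqref{prop}, $\bu-\beta_i\be_1$ is proportional to $\bw_N(\alpha)$. Its norm is bounded below, because $\bu$ is not a multiple of $\be_1$. Thus $|\xi-\beta_i|\gg|R_N(\alpha)|/|\bw_N(\alpha)|$, and (i) and (ii) give
$$-\log|\xi-\beta_i|\le\theta\tau k^N\log b+O(N).$$
As $h(\beta_i)\asymp k^N$, this forces $\tau>0$. Since $N=O(\log h(\beta_i))$, it will contradict \eqref{fail} once we know that
\begin{equation}\label{goal}
h(\beta_i)\ge(\tau/\omega)k^N\log b-O(N).
\end{equation}

If $\tau=\omega\delta$, then \eqref{goal} follows from (iv). Suppose that $\tau<\omega\delta$, and fix $M$. Taking heights in \eqref{prop} and using \eqref{un}, we find
$$h(\beta_i)+O(k^{N-M})\ge h(\bw_M(\alpha_{N-M}))=\delta_Mk^{N-M}\log b+O_M(1),$$
where the first implied constant does not depend on $M$. Letting $i\to\infty$ and then $M\to\infty$, we get $\liminf h(\beta_i)/(k^N\log b)\ge\delta>\tau/\omega$. So \eqref{goal} holds in this case too.
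\end{proof}

\section{Homogeneous equations and regular series}\label{homsec}

In this section, we show that among homogeneous equations only infinite products can give an exponent above $\max\{2,\theta k^d\}$.

\begin{thm}\label{homgeneral}
In Theorem \ref{general}, suppose that \eqref{MFE} is homogeneous. Then
$$\mu_K(F(\alpha))\le\max\{2,\theta(k^d+1)\}.$$
Moreover, if $\mu_K(F(\alpha))>\max\{2,\theta k^d\}$, then $F(\alpha)=G(\alpha_n)$ for some $n$ and some $G\in K[[x]]$ with $G(x^{k^d})/G(x)\in K(x)$.
\end{thm}

\begin{proof}
We may assume that $\mu_K(F(\alpha))>\max\{2,\theta k^d\}$. Theorem \ref{general} then forces $r=d+1$. Since the equation is homogeneous, the span $V$ of $F_2,\ldots,F_r$ is stable under $x\mapsto x^k$, and $A$ is block diagonal with blocks of sizes $1$ and $d$. By Proposition \ref{reduce}, we may pass to the setting of Notation \ref{notn2} with $\mu>\theta k^d$, where the first entry of every $\bu_n$ is zero.

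Take $\bw$ from Corollary \ref{single} and replace its first entry by zero to obtain $\bw'$. Let $\bv_M$ be a polynomial vector with coprime entries proportional to $\Phi^M\bw'$. By \eqref{prop},
\begin{equation}\label{uv}
\bu_{N_i-M}\in K^\times\cdot\bv_M(\alpha_{N_i-M}).
\end{equation}
Taking heights, using \eqref{un} and letting $i\to\infty$, we see that $\deg\bv_M\le D_0$ for some $D_0$ independent of $M$. The nonzero series $G_M=\bv_M\bF$ lie in $V$, and by \eqref{Phi},
\begin{equation}\label{GM}
G_{M+l}(x)\in K(x)^\times\cdot G_M(x^{k^l}).
\end{equation}

If $\zeta^{k^j}=1$, iterating the system $j$ times gives $\bF(\zeta x)=S_\zeta(x)\bF(x)$ for a matrix $S_\zeta$ over $\overline K(x)$. Let $Z_j$ be the set of $\bv\in\overline K[x]^r$ of degree at most $D_0$ such that $\bv(\zeta x)S_\zeta(x)$ and $\bv(x)$ are dependent over $\overline K(x)$ whenever $\zeta^{k^j}=1$. These sets form a decreasing chain of Zariski closed subsets of an affine space, so the chain is constant from some index $M_0$ on. The $F_i$ remain independent over $\overline K(x)$, so \eqref{GM} gives $\bv_M\in Z_M$. Therefore, for $M\ge M_0$, we have $G_M(\zeta x)/G_M(x)\in\overline K(x)$ for every $\zeta$ whose order divides a power of $k$.

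As $\dim V=d$, the series $G_{M_0},\ldots,G_{M_0+d}$ are dependent. Take a relation $\sum_{j\in I}H_j=0$ among them, with $H_j\in\overline K(x)^\times G_j$ and $I$ minimal and nonempty. Then $I$ contains two indices $j<j'$. On substituting $\zeta x$ for $x$, minimality shows that all the terms are multiplied by the same rational function. So the Laurent series $H_{j'}/H_j$ is invariant under $x\mapsto\zeta x$ for infinitely many roots of unity $\zeta$, and is constant. Hence $G_{j'}/G_j$ lies in $\overline K(x)\cap K((x))=K(x)$.

Put $l=j'-j\le d$. By \eqref{GM}, $G_j$ satisfies a homogeneous $k^l$-Mahler equation of order one. By \eqref{uv}, the value $\xi$ is a constant multiple of $G_j(\alpha_{N_i-j})$. Theorem \ref{general}, applied in base $k^l$, gives $\mu_K(\xi)\le\max\{2,\theta(k^l+1)\}$. Since $k^{d-1}+1\le k^d$, we must have $l=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hom}]
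The bound for the exponent is contained in Theorem \ref{homgeneral}. Suppose that $\theta(k^d+1)>2$. If the exponent is at most $\max\{2,\theta k^d\}$, the logarithmic inequality is immediate. Otherwise we apply Theorem \ref{log} to $G$, with base $k^d$ and order one.
\end{proof}

\begin{proof}[Proof of the upper bound in Corollary \ref{regular}]
We follow Becker's argument \cite{Be}, keeping track of the order. Let $f_i(x)$ be the generating series of a basis for the span of the $k$-kernel, and let $V$ be their span over $\Q(x)$. Sorting exponents modulo $k$ shows that $V$ is contained in the span of the $f_i(x^k)$, whose dimension is at most $\dim V$. So the two spaces coincide, and $V$ is stable under $x\mapsto x^k$. Hence $\sum f(n)x^n$ satisfies a homogeneous equation of order at most $L$. Regular sequences have polynomial growth \cite{AS}, so Theorem \ref{hom} applies at $1/b$.
\end{proof}

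\section{Extremal examples}\label{ex}

In this section, we prove the assertions of optimality. Put $\kappa=k^{d+1}$, so that $\omega=(\kappa-1)/(k-1)$, and let
$$R(x)=\frac x{1-x}-\frac{kx^k}{1-x^k},\qquad E(x)=\sum_{j\ge0}\kappa^jR(x^{\kappa^j})=x+\cdots\in\Z[[x]].$$
Thus $E$ consists of every $(d+1)$-th term of the telescoping series $\sum_jk^jR(x^{k^j})$. It converges in the open unit disc at every place, and it satisfies
$$\sum_{i=0}^dk^iE(x^{k^i})=\sum_{j\ge0}k^jR(x^{k^j})=\frac x{1-x},$$
which is an equation of order $d$. The following result completes the proofs of Theorems \ref{main} and \ref{log}.

\begin{prop}\label{ex1}
For all $K$, $v$ and $\alpha$, we have $E(\alpha)\notin K$ and $\mu_K(E(\alpha))=\max\{2,\theta\omega\}$. If $b\geq 2$ and $b\equiv1\pmod k$, there are infinitely many fractions $p/q$ with
$$|E(1/b)-p/q|\ll q^{-\omega}(\log q)^{1-\omega/(d+1)},$$
and here the exponent of $\log q$ is negative.
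\end{prop}

\begin{proof}
The function $R$ has no pole at $1$ or at $\infty$, so its degree is $k-1$. The sum $E_n$ of the first $n$ terms of $E$ therefore has degree at most $(\kappa^n-1)/\omega$, while
$$E(x)-E_n(x)=\kappa^nE(x^{\kappa^n})$$
vanishes to order exactly $\kappa^n$. Hence $E$ is not rational. Lemma \ref{LI} gives $E(\alpha^{\kappa^n})\notin K$ for large $n$, and so $E(\alpha)\notin K$. Furthermore,
$$h(E_n(\alpha))\le\frac{\kappa^n}\omega h(\alpha)+O(n^2),\qquad-\log|E(\alpha)-E_n(\alpha)|_v=\theta\kappa^nh(\alpha)+O(n).$$
Thus $\mu_K(E(\alpha))\ge\theta\omega$. Dirichlet's theorem and Theorem \ref{general} give the stated equality.

Let $P(y)=1+y+\cdots+y^{k-1}$. Then $P(y)R(1/y)=(P(y)-k)/(y-1)\in\Z[y]$. If $b\equiv1\pmod k$, then $k$ divides each $P(b^{\kappa^j})$, and it divides $\kappa^j$ for $j\ge1$. So
$$q_n=k^{1-n}\prod_{j<n}P(b^{\kappa^j})\asymp k^{-n}b^{\kappa^n/\omega}$$
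is a denominator for $E_n(1/b)$. The error is of the order of $\kappa^nb^{-\kappa^n}\asymp\kappa^nk^{-n\omega}q_n^{-\omega}$. The second assertion follows, since $\log q_n\asymp\kappa^n=k^{n(d+1)}$ and $\omega>d+1$.
\end{proof}

Next we show that Theorem \ref{homgeneral} cannot be improved.

\begin{prop}\label{ex2}
Let $\kappa=k^d$, and suppose that $K$ contains a primitive $(\kappa+1)$-th root of unity $\zeta$. The product
$$G(x)=\prod_{j\ge0}\frac{1-\zeta x^{\kappa^j}}{1-\zeta^{-1}x^{\kappa^j}}$$
satisfies a homogeneous $k$-Mahler equation of order $d$. For all $v$ and $\alpha$, we have $G(\alpha)\notin K$ and $\mu_K(G(\alpha))=\max\{2,\theta(k^d+1)\}$.
\end{prop}

\begin{proof}
The equation is $(1-\zeta^{-1}x)G(x)=(1-\zeta x)G(x^{k^d})$. Since $\zeta^\kappa=\zeta^{-1}$, the polynomial $1-\zeta^{\pm1}x$ divides $1-\zeta^{\mp1}x^\kappa$. So the product of the first two factors of $G$ has degree at most $\kappa-1$. Grouping the factors in pairs, we see that the product $G_n$ of the first $2n$ factors satisfies
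$$\deg G_n\le\frac{\kappa^{2n}}{\kappa+1},\qquad h(G_n(\alpha))\le\frac{\kappa^{2n}}{\kappa+1}h(\alpha)+O(n).$$
As $G(x)=1+(\zeta^{-1}-\zeta)x+\cdots$ and $\zeta^2\ne1$, we have $\nu(G-G_n)=\kappa^{2n}$ and $|G(\alpha)-G_n(\alpha)|_v\asymp|\alpha|_v^{\kappa^{2n}}$. We conclude as in Proposition \ref{ex1}.
\end{proof}

Our last example has integer coefficients and completes the proof of Corollary \ref{regular}. For $\kappa=3$ it belongs to a family studied by Badziahin \cite[Theorem 3]{Ba}.

\begin{prop}\label{ex3}
Let $\kappa=k^d$, let $s(n)$ be the sum of the base $\kappa$ digits of $n$, and put $G(x)=\sum_{n\ge0}2^{s(n)}x^n$. Then $G$ satisfies a homogeneous $k$-Mahler equation of order $d$, and the $k$-kernel of its coefficients spans a space of dimension at most $d$. For every integer $b\ge2$, the number $G(1/b)$ is irrational and $\mu(G(1/b))\ge k^d$.
\end{prop}

\begin{proof}
We have $G(x)=P(x)G(x^\kappa)$, where $P(x)=(1-2^\kappa x^\kappa)/(1-2x)$ is a polynomial of degree $\kappa-1$. For $n$ with base $k$ digits $n_0,n_1,\ldots$, put
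$$f_j(n)=\prod_{i\geq 0}2^{n_ik^{(i+j)\bmod d}}.$$
Then $f_0(n)=f_d(n)=2^{s(n)}$, and $f_j(kn+l)=2^{lk^j}f_{j+1}(n)$ for $0\le j<d$ and $0\le l<k$. This proves the claim about the kernel.

We have $(1-2x)G(x)=1+(2-2^\kappa)x^\kappa+\cdots$. So the numbers
$$\beta_n=\frac1{1-2b^{-\kappa^n}}\prod_{j<n}P(b^{-\kappa^j})$$
satisfy $|G(1/b)-\beta_n|\asymp b^{-\kappa^{n+1}}$ for large $n$. The product has a denominator dividing $b^{\kappa^n-1}$, so $\beta_n$ has a denominator dividing $b^{\kappa^n}-2$. Hence $G(1/b)$ is irrational, with exponent at least $\kappa$.
\end{proof}

\end{document}
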